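# A uniform asymptotic formula for rational points on quadric surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Q$ be an integral quaternary quadratic form of non-square discriminant. We prove that $Q$ has $c_QB^2+O_\varepsilon(B^{4/3+\varepsilon})$ primitive zeros of height at most $B$. Here $c_Q$ is the product of local densities, and the implied constant does not depend on $Q$. This replaces an upper bound of Browning and Heath-Brown by an asymptotic formula, and removes their hypothesis on the square-full part of the discriminant.

## 1. Introduction

Let $Q(x)=x^TMx$, where $M$ is a symmetric $4\times4$ integer matrix with coprime entries. Every quadric surface over $\mathbb Q$ has such an equation. **Throughout, $\Delta=\det M$ is not a square.** Write $|x|$ and $\|M\|$ for sup norms, and put
$$N(B)=\#\{x\in\mathbb Z^4_{\rm prim}:Q(x)=0,\ |x|\le B\}.$$
Let $\chi$ be the primitive character attached to $\mathbb Q(\sqrt\Delta)$, let $D$ be its conductor, and let $\Delta_{\rm bad}$ be the square-full part of $\Delta$. Define
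$$\sigma_\infty=\lim_{t\to0^+}\frac{\operatorname{vol}\{|x|\le1:|Q(x)|\le t\}}{2t},\qquad
\sigma_p=\lim_{k\to\infty}\frac{\#\{x\bmod p^k:p^k\mid Q(x)\}}{p^{3k}},$$
and set $\mathfrak S=\prod_p\sigma_p$ and $c_Q=\sigma_\infty\mathfrak S/\zeta(2)$.

### Previous results

For fixed $Q$, work of Heath-Brown [10] gives $N(B)=(c_Q+o(1))B^2$. Browning and Heath-Brown [3], refining [2], proved that if $\Delta_{\rm bad}\le B^{1/20}$ then
$$N(B)\ll_\varepsilon\varpi(\Delta)\Delta_{\rm bad}^{1/4+\varepsilon}\Big(\frac{\|M\|^4}{|\Delta|}\Big)^{5/8}\prod_{p\le B}\Big(1+\frac{\chi(p)}p\Big)\Big(B^{4/3}+\frac{B^2}{|\Delta|^{1/4}}\Big),\tag{1}$$
where $\varpi(\Delta)=\prod_{p\mid\Delta}(1+1/p)$. They left open whether a power of $\|M\|^4/|\Delta|$ is necessary. They also conjectured that $N(B)\ll B^2$ uniformly, and this was proved by Comtat [7].

For diagonal forms, Browning and Verzobio [5] recently proved
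$$N(B)\ll_\varepsilon B^\varepsilon\Big(B^{4/3}+\frac{G^{1/2}\|M\|}{|\Delta|^{1/3}}B^{5/3}+\frac{G^{1/2}\|M\|^{1/2}}{|\Delta|^{1/3}}B^2\Big),\tag{2}$$
where $G$ is the greatest common divisor of the $2\times2$ minors of $M$. Asymptotic formulae for diagonal forms, with error terms depending on the coefficients, appear in [1], [4] and [11].

### New results

**Theorem 1.** *For all $Q$ as above, all $B\ge1$ and all $\varepsilon>0$,*
$$N(B)=c_QB^2+O_\varepsilon(B^{4/3+\varepsilon}).$$
*The implied constant depends only on $\varepsilon$.*

Let $g$ be the largest integer whose square divides every $2\times2$ minor of $M$, and put
$$H=\|{\wedge^2}M\|^{1/2}/g\ge1.$$

**Theorem 2.** *We have $H\gg\|M\|^{1/3}$ and*
$$c_Q\ll_\varepsilon H^{-1+\varepsilon},\qquad c_Q\ll_\varepsilon\Delta_{\rm bad}^{1/6+\varepsilon}L(1,\chi)\|M\|^{-1/3}|\Delta|^{-1/6}.$$
*Consequently*
$$N(B)\ll_\varepsilon B^{4/3+\varepsilon}+\Delta_{\rm bad}^{1/6+\varepsilon}\Big(\frac{\|M\|^4}{|\Delta|}\Big)^{-1/12}L(1,\chi)\frac{B^2}{|\Delta|^{1/4}}\tag{3}$$
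*and*
$$N(B)\ll_\varepsilon B^{4/3+\varepsilon}+B^2H^{-1+\varepsilon}.\tag{4}$$

Compared with (1), the bound (3) has no hypothesis on $\Delta_{\rm bad}$ and no factor $\varpi(\Delta)$. The exponent $5/8$ becomes $-1/12$, and the secondary term is independent of $Q$. (The example in [3] that forces the exponent $1/4$ of $\Delta_{\rm bad}$ is an imprimitive form.)

The bound (4) holds for non-diagonal forms. It removes the middle term of (2), and saves at least $\|M\|^{1/6-\varepsilon}$ in the last term.

There are two limitations. First, our secondary term carries a factor $B^\varepsilon$. So (1) can still be sharper, by at most this factor, when its term $B^{4/3}$ essentially dominates and $\Delta_{\rm bad}\|M\|^4/|\Delta|=B^{o(1)}$. Second, we do not treat square discriminants. For those, (1) already follows from Comtat's uniform bound $O(B^2\log B)$.

**Remark.** The exponent $4/3$ cannot be lowered below $5/4$, even for a fixed form. The primitive zeros of $x_1x_2-x_3^2-x_4^2$ are $\pm(|z|^2,|w|^2,\Re z\bar w,\Im z\bar w)$, with $z,w\in\mathbb Z[i]$ coprime. Let $R(B)=\#\{z\in\mathbb Z[i]:|z|^2\le B\}$. Then $R(B)^2-1=2\sum_{\mathfrak d}N(B/\mathrm N\mathfrak d)$, summed over non-zero ideals. An error $O(B^\theta)$ with $\theta>1$ therefore gives an error $O(B^{\theta-1})$ in the Gauss circle problem, where exponents below $1/4$ are impossible by Hardy's theorem.

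### Method

For $H\ge B^{2/3}$ we slice by planes of height $O(B^{1/3})$, as in [2, 3]. The new ingredient is a count of the planes according to the height of the conic they cut out (Lemma 5).

For $H\le B^{2/3}$ we use the delta symbol of Duke, Friedlander and Iwaniec [8], as in [10]. Uniformity in $Q$ comes from a change of lattice and a duality estimate for the number of frequencies (Lemma 7).

## 2. Conventions

By [3, Lemma 4.2], $N(B)\ll B$ unless $\|M\|\ll B^{20}$. In the proofs of §§3–5 we may therefore assume $\|M\|\ll B^{20}$.

We write $X\lessapprox Y$ if $X\ll_\varepsilon B^\varepsilon Y$ for every $\varepsilon>0$. For $0<|n|\ll B^{O(1)}$ we freely use $\tau(n)\lessapprox1$. We also use that only $\lessapprox1$ integers up to $B^{O(1)}$ are composed of primes dividing $n$. Since $\Delta$ is not a square, $Q$ has no totally isotropic plane over $\mathbb Q$.

At each place $v$ we may diagonalise $Q=\sum d_ix_i^2$ with $|d_1|_v\ge\dots\ge|d_4|_v$. The change of basis is orthogonal at $\infty$ and unimodular at odd primes. At $2$ it is bounded and has bounded inverse. The same holds for ternary forms. *In local inequalities the implied constant is $1$ at odd primes, and absolute at $2$ and $\infty$.* Thus $|d_1|_v\asymp\|M\|_v$ and
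$$|d_1d_2|_\infty\asymp g^2H^2,\qquad |d_1d_2|_p\gg p^{-1}|g|_p^2.\tag{5}$$
We have $|d_1d_2|_v^3\gg|d_1|_v^2|\Delta|_v$ and $\prod_v|d_1d_2|_v\ll H^2$. Multiplying over all places gives the lower bound in
$$\|M\|^{1/3}\ll H\ll\|M\|,\tag{6}$$
and the upper bound is clear.

We use the following standard geometry of numbers [6]. Let $\lambda_1\le\dots\le\lambda_n$ be the successive minima of a lattice $\Lambda$ with respect to a symmetric convex body $K$.

- We have $\prod\lambda_i\asymp\det\Lambda/\operatorname{vol}K$ and $\#(K\cap\Lambda)\ll\prod\max(1,\lambda_i^{-1})$.
- There is a basis $f_i$ with $\|f_i\|_K\asymp\lambda_i$ such that $\sum a_if_i\in K$ implies $a_i\ll\lambda_i^{-1}$.
- The minima of the dual lattice with respect to the polar body satisfy $\lambda_i\lambda^*_{n+1-i}\asymp1$.

## 3. An upper bound

**Proposition 3.** *For all $Q$ and all $B\ge1$ we have $N(B)\lessapprox B^{4/3}+B^2/H$.*

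Let $M^*$ be the adjugate of $M$, and put
$$Q^*(c)=c^TM^*c,\qquad\Phi(c)=\Delta^{-1}\big(Q^*(c)M^*-(M^*c)(M^*c)^T\big).$$
Both are covariant under changes of basis. By Jacobi's identity, the entries of $\Phi$ are integral quadratic forms in $c$. When $c=(0,0,0,1)$, $Q^*(c)$ is the determinant of $Q|_{c^\perp}$, and $\Phi(c)$ is its adjugate bordered by zeros. In diagonal coordinates, with $\{i,j,k,l\}=\{1,2,3,4\}$,
$$\Phi_{ii}=d_jd_kc_l^2+d_jd_lc_k^2+d_kd_lc_j^2,\qquad\Phi_{ij}=-d_kd_lc_ic_j.\tag{7}$$
For primitive $c$, let $\gamma(c)$ be the largest integer whose square divides $\Phi(c)$, and put
$$Y(c)=\|\Phi(c)\|^{1/2}/\gamma(c)\ge1.$$

The next lemma sharpens the conic estimates of [3, §2].

**Lemma 4.** *Let $c$ be primitive, with $|c|\ll B$ and $Q^*(c)\ne0$. Then the conic $Q(x)=c\cdot x=0$ has $\lessapprox1+B/Y(c)$ rational points of height at most $B$.*

*Proof.* Represent the points by primitive vectors, and put $b(x,x')=x^TMx'$. This is a non-zero integer for distinct points of the conic. We split the points into classes, each containing at most one point. Put $B_\infty=B$ and $B_p=1$.

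Let $v=\infty$ or $v\mid2Q^*(c)$. Diagonalise $Q|_{c^\perp}$ as $\sum\mu_iy_i^2$, with $|\mu_1|_v\ge|\mu_2|_v\ge|\mu_3|_v$ and $|y_i|_v\ll B_v$. Then
$$|\mu_3|_v\asymp|Q^*(c)|_v/\|\Phi(c)\|_v.$$
Put $\xi_\pm=\sqrt{\mu_1/\mu_3}\,y_1\pm\sqrt{-\mu_2/\mu_3}\,y_2$. The form is $\mu_3(\xi_+\xi_-+y_3^2)$, so our points satisfy $|\xi_+\xi_-|_v\ll B_v^2$.

Classify the points by which of $|\xi_\pm|_v$ is larger, and by $R=\max(|\xi_+|_v,|\xi_-|_v,B_v)$, taken dyadically at $\infty$. There are $O(1+v_p(Q^*(c)))$ classes at $p$ and $O(\log2B)$ at $\infty$, hence $\lessapprox1$ in all. Within a class, one of $\xi_\pm$ is $\ll R$ and the other is $\ll B_v^2/R$. Therefore
$$|b(x,x')|_v\ll|\mu_3|_vB_v^2.\tag{8}$$

Next set aside one point $x_0$. Classify the others by the parities of $v_p(b(x,x_0))$ for odd $p\mid Q^*(c)$. The Gram determinant $2b(x_0,x)b(x_0,x')b(x,x')$ is $Q^*(c)$ times a square. So $v_p(b(x,x'))\equiv v_p(Q^*(c))\pmod2$ for distinct points in one class. With (8), this gives
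$$v_p(b(x,x'))\ge v_p(Q^*(c))-2v_p(\gamma(c)).$$
At $2$ the same inequality holds up to $O(1)$, by (8). Hence
$$|b(x,x')|\gg|Q^*(c)|/\gamma(c)^2.\tag{9}$$

Finally, for each class there are real coordinates $z_i\ll B$ in which the form is $\pm\mu_3(z_1^2+z_2^2-z_3^2)$. This is immediate if $\mu_1\mu_2>0$. Otherwise it follows on rescaling the two factors $\xi_\pm$ by $B/R$ and $R/B$. Write $(z_1,z_2)=z_3(\cos\theta,\sin\theta)$ and split the range of $\theta$ into $k$ equal arcs. On one arc,
$$|b(x,x')|=|\mu_3z_3z_3'|\big(1-\cos(\theta-\theta')\big)\ll\frac{|Q^*(c)|B^2}{\|\Phi(c)\|k^2}.$$
This contradicts (9) for a suitable $k\ll1+B/Y(c)$. ∎

**Lemma 5.** *Let $1\le C\ll B$ and $Y\ge1$. The number of primitive $c$ with $|c|\le C$, $Q^*(c)\ne0$ and $Y(c)\le Y$ is*
$$\lessapprox CY+C^3Y/H.$$

*Proof.* We first record a local inequality. By (7), both $d_1d_2c_3c_4$ and
$$d_1d_2\big(c_4^2-(d_4/d_3)c_3^2\big)=\Phi_{33}-(d_4/d_3)\Phi_{44}$$
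are $\ll\|\Phi(c)\|_v$. This bounds the product and the difference of $c_4^2$ and $(d_4/d_3)c_3^2$, whence
$$|d_1d_2c_4^2|_v\ll\|\Phi(c)\|_v.\tag{10}$$
Let $\Sigma$ consist of $\infty$ and the primes dividing $2\Delta$. For $p\notin\Sigma$, (10) holds for every ordering of the coordinates, so $p\nmid\Phi(c)$.

After splitting into $\lessapprox1$ classes, it suffices to bound a set $S$ on which $|c|_v$, $\|\Phi(c)\|_v$ and $|Q^*(c)|_v$ are constant for each $v\in\Sigma$, up to a factor $2$ at $\infty$. We may assume $|c|\asymp C$. Then $\gamma(c)=\gamma$ is constant, and
$$\gamma^2\mid\Phi(c),\qquad\|\Phi(c)\|\le\gamma^2Y^2.\tag{11}$$

*Step 1: reduction to a hyperplane.* By (5), (10) and (11), the real coordinate $c_4$ is $O(\gamma Y/(gH))$. Since valuations are integers, the $p$-adic coordinate satisfies $|c_4|_p\ll|\gamma/g|_p$. Thus $S$ lies in a symmetric convex body of volume $O(C^3\gamma Y/(gH))$ and in a lattice of determinant $\gg\gamma/g$.

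If $S$ spans $\mathbb Q^4$, this gives $\#S\ll C^3Y/H$. So assume that $S$ lies in a three-dimensional rational subspace $W$.

*Step 2: the vectors are nearly parallel.* From (7), for $\{j,k,l\}=\{2,3,4\}$,
$$\Phi_{jl}\Phi_{kl}-\Phi_{jk}\Phi_{ll}=d_1c_jc_kQ^*(c),\qquad\Phi_{kk}\Phi_{ll}-\Phi_{kl}^2=(d_1c_j^2+d_jc_1^2)Q^*(c).$$
Put $s_v=\|\Phi(c)\|_v|d_1Q^*(c)|_v^{-1/2}$. Since $Q^*(c)$ is a non-zero integer, (6) and (11) give
$$\prod_{v\in\Sigma}s_v\ll Y^2H^{-1/2}.$$

Choose $j\in\{2,3,4\}$ with $|c_j|_v$ maximal. The identities show that $c_k$, $c_l$ and $c_j-\zeta c_1$ are all $\ll s_v$, for one of the two roots $\zeta\in\overline{\mathbb Q}_v$ of $\zeta^2=-d_j/d_1$. Split $S$ according to $(j,\zeta)$ at each $v\in\Sigma$. This creates at most $6^{\#\Sigma}\lessapprox1$ classes. Within one class,
$$|c\wedge c'|_v\ll\min(s_v,|c|_v)\,|c|_v.$$

Fix $c_0\in S$. We obtain an integer $r\ge1$ and a real number $0<s\le C$ such that $r\mid c\wedge c_0$ and $|c\wedge c_0|\ll sC$ on $S$, with $s/r\ll\min(C,Y^2H^{-1/2})$. Taking the geometric mean of these two bounds gives
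$$sC/r\ll CY(C^2/H)^{1/4}\le CY+C^3Y/H.\tag{12}$$

Let
$$\Lambda=\{c\in W\cap\mathbb Z^4:r\mid c\wedge c_0\},\qquad K=\{c\in W_{\mathbb R}:|c|\le C,\ |c\wedge c_0|\ll sC\}.$$
Take a basis $f_1,f_2,f_3$ as in §2, and put $n_i=1/\lambda_i$. Since $c_0$ is primitive, $r\mid f_1\wedge f_2$. Also $|c\wedge c'|\ll sC$ for all $c,c'\in K$. Hence
$$n_1\ll C,\qquad n_1n_2\ll sC/r.$$
If $n_3<1$ then $\#S\ll C+sC/r$, and (12) finishes the proof. So assume $n_3\ge1$.

*Step 3: a good direction.* Let $\phi_v$ be the largest $v$-adic size of a coefficient of $\Phi(\sum a_if_i)$, viewed as a matrix of quadratic forms in the $a_i$.

The space $W\otimes\mathbb Q_v$ contains a unit vector with $c_1=c_2=0$ in diagonal coordinates. By (7), this vector has $\|\Phi(c)\|_v\gg|d_1d_2|_v$. Now $\Lambda\supset r(W\cap\mathbb Z^4)$, and $K$ contains a ball of radius $\gg s$. Therefore
$$\phi_p\gg p^{-1}|rg|_p^2,\qquad\phi_\infty\gg(sgH/C)^2.\tag{13}$$

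Put $u=f_3+tf_2+t^3f_1$. Then $\Phi(u)$ has degree at most $6$ in $t$, with the same coefficients as before. For each prime $p\ge7$ in $\Sigma$, we have $\|\Phi(u)\|_p=\phi_p$ unless $t$ lies in one of at most six classes modulo $p$. By inclusion–exclusion, there are $25$ positive integers $t\ll49^{\#\Sigma}\lessapprox1$ avoiding all these classes.

By Lagrange interpolation, at each $v\in\{2,3,5,\infty\}$ all but six of these integers satisfy $\|\Phi(u)\|_v\gtrapprox\phi_v$. Fix a $t$ that works at all four places.

*Step 4: slicing.* The set $S$ is covered by $\lessapprox n_1n_2\ll sC/r$ lines $\{c'+au:a\in\mathbb Z\}$. On such a line, for each $v\in\Sigma$, take the entry of $\Phi(c'+au)$ whose leading coefficient in $a$ is $v$-adically largest. Factor it over $\overline{\mathbb Q}_v$. By (11), $a$ is close to one of its two roots.

At $\infty$, (13) confines $a$ to two intervals of length $\lessapprox\gamma YC/(sgH)$. At $p\ge7$ the distance to a root is at most $p^{1/2}|\gamma/(rg)|_p$. Two integers near the same root therefore satisfy $|a-a'|_p\le|\gamma/(rg)|_p$. At $p\le5$ the same holds up to a factor $\lessapprox1$.

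So $a$ lies in $\lessapprox1$ residue classes to a modulus $\gtrapprox\gamma/(rg)$. Each line thus contains $\lessapprox1+YCr/(sH)$ points of $S$. Hence $\#S\lessapprox sC/r+C^2Y/H$, and (12) completes the proof. ∎

*Proof of Proposition 3.* By Siegel's lemma, each point lies on a plane $c\cdot x=0$ with $c$ primitive and $|c|\le C$, where $C\asymp B^{1/3}$. If $Q^*(c)=0$, the section is a pair of conjugate lines and has one rational point. For the other planes, use Lemma 4 and then apply Lemma 5 to dyadic ranges of $Y(c)$. This gives
$$N(B)\lessapprox C^4+BC+BC^3/H.\qquad∎$$

## 4. A smoothed count: preparations

Fix an even smooth function $\psi\ge0$ of integral $1$, supported in $[-1,1]$. For $0<\eta\le1/4$ and either choice of $\kappa=1\pm\eta$, put
$$f_0=1_{[-\kappa,\kappa]}*\eta^{-1}\psi(\cdot/\eta),\qquad f^\pm(x)=\prod_{j=1}^4f_0(x_j).$$
Let $\sigma_\infty(f)=\iint f(x)e(\alpha Q(x))\,dx\,d\alpha$. This is the integral of $f$ against the Leray measure on $Q=0$, which gives mass $\sigma_\infty$ to $[-1,1]^4$.

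**Proposition 6.** *If $H\le B^{2/3}$ and $1/(4B)\le\eta\le1/4$, then*
$$\sum_{x\in\mathbb Z^4,\ Q(x)=0}f^\pm(x/B)=\sigma_\infty(f^\pm)\mathfrak SB^2+O_\varepsilon\big(B^{1+\varepsilon}(H/\eta)^{1/2}\big).$$

The proof occupies §§4–5.

### 4.1. Changing the lattice

For $x,y\in\mathbb Z^4$ we have
$$M_{ij}\,x^TMy\equiv(Mx)_j(My)_i\pmod{g^2}.$$
So every zero of $Q$ modulo $g^2$ lies in the lattice $\{x:g\mid Mx\}$, and the bilinear form of $Q/g^2$ is integral on this lattice. By Smith normal form, its index is $g$.

At an odd prime $p$, the new form diagonalises as $\sum u_ip^{e_i}x_i^2$ with units $u_i$, where $0=e_1\le e_2\le e_3\le e_4$ and $e_2\le1$. If the exponents are $(0,1,1,1)$, we also impose $p\mid x_1$, which every zero satisfies, and divide the form by $p$. The exponents then become $(0,0,0,1)$. Let $g_1$ be the product of these primes.

We obtain a lattice $L$ of index $gg_1$ that contains all integer zeros. On $L$, the form $Q_1=Q/(g^2g_1)$ has an integral Gram matrix, of determinant $\Delta_1\in\Delta\mathbb Q^{\times2}$. Moreover:

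$(*)$ *At each odd prime, if $e_4>0$ then at most two of the $e_i$ equal $e_4$.*

All zeros modulo a high power of $p$ lie in $L\otimes\mathbb Z_p$. Hence the singular series $\mathfrak S_1$ of $(L,Q_1)$ satisfies $\mathfrak S=g\mathfrak S_1$.

Let $X_i$ be real orthonormal coordinates diagonalising $Q$, and put
$$z_1=|d_1/d_2|^{1/2}X_1/B,\qquad z_i=X_i/B\quad(i=2,3,4).$$
Real zeros with $|x|\le2B$ have $|z_i|\le4$. **Until the end of §5 we use the coordinates $z$.** In these coordinates $L$ has determinant $1/V$, and the largest coefficient of $Q_1$ has size $T_0^2$, where
$$V=\frac{B^4|d_2/d_1|^{1/2}}{gg_1},\qquad T_0^2=\frac{B^2|d_2|}{g^2g_1},\qquad\frac V{T_0^2}\asymp\frac{B^2}H.$$
Since $1\le|\Delta_1|\le T_0^8/V^2$, we have $T_0\gg1$. Put $T=\lceil T_0\rceil$ and $\Theta=B^2V^{-1/2}\ge1$. Then
$$Q_1(z)=z\cdot Az,\quad A=T^2\operatorname{diag}(\delta_i),\quad|\delta_i|\le1,\qquad\Theta T\asymp BH^{1/2}.\tag{14}$$

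The map $x/B\mapsto z$ does not contract lengths. So every sublattice of $L$ of rank $j$ has determinant at least $B^{-j}$. Taking $j=1$ and $j=3$ gives, for Euclidean lengths,
$$|y|_2\ge1/B\quad(0\ne y\in L),\qquad|c|_2\ge V/B^3\quad(0\ne c\in L^*).\tag{15}$$

### 4.2. Counting frequencies

Call a lattice $\Lambda$ *admissible* if $AL\subset\Lambda\subset L^*$. Write $\iota(\Lambda)=[L^*:\Lambda]$, so that $\iota(\Lambda)\le|\Delta_1|$.

**Lemma 7.** *Let $\Lambda$ be admissible, and let $\rho>0$, $|\delta_i|\le w_i\le1$ and $w=\prod w_i$. If a symmetric convex body $K$ contains the box $|c_i|\le\rho Tw_i$, then*
$$\#(K\cap\Lambda\setminus\{0\})\ll(1+\rho^{-3})\frac{\Theta\operatorname{vol}K}{V\sqrt{w\,\iota(\Lambda)}}.$$

*Proof.* Write $\iota=\iota(\Lambda)$. We may suppose that $K\cap\Lambda$ spans a space of dimension $4-j$, with $0\le j\le3$. By §2,
$$\#(K\cap\Lambda)\ll\frac{\operatorname{vol}K}{V\iota\,\lambda_1^*\cdots\lambda_j^*}.\tag{16}$$
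This suffices if $j=0$. Otherwise let $U$ be the span of vectors attaining $\lambda_1^*,\dots,\lambda_j^*$. Put $\Gamma=\Lambda^*\cap U$ and $\Gamma_0=L\cap U$, so that $[\Gamma:\Gamma_0]\le\iota$.

Let $\det_w$ and $\det_0$ denote determinants with respect to the norms
$$\|x\|_w=T\Big(\sum w_i^2x_i^2\Big)^{1/2},\qquad\|y\|_0=T|y|_2.$$
Hadamard's inequality and the bounds $w_i\le1$ give
$$\lambda_1^*\cdots\lambda_j^*\ge\rho^j\det\nolimits_w\Gamma,\qquad\det\nolimits_w\Gamma\ge\frac w\iota\det\nolimits_0\Gamma_0.$$

The pairing $x\cdot Ay$ is integral on $\Lambda^*\times L$, and is at most $\|x\|_w\|y\|_0$ in size. If it is non-degenerate on $U$, taking its determinant gives $\det_w\Gamma\,\det_0\Gamma_0\ge1$.

Otherwise its radical on $U$ is rational and totally isotropic, hence a line. Let $x_0$ and $y_0$ generate the intersections of this line with $\Gamma$ and $\Gamma_0$. The same argument applied to the quotient of $U$ by the line gives
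$$\det\nolimits_w\Gamma\,\det\nolimits_0\Gamma_0\ge\|x_0\|_w\|y_0\|_0\ge|Ax_0|_2|y_0|_2\ge\Theta^{-2}.$$
The last step uses (15) and $0\ne Ax_0\in L^*$.

In both cases $\det_w\Gamma\ge\Theta^{-1}(w/\iota)^{1/2}$. Insert this in (16). ∎

### 4.3. Exponential sums

For $c\in L^*$ put $Q_1^*(c)=\Delta_1\,c\cdot A^{-1}c\in\mathbb Z$ and
$$S_q(c)=\sum_{\substack{a\bmod q\\(a,q)=1}}\ \sum_{x\in L/qL}e\Big(\frac{aQ_1(x)+c\cdot x}q\Big).$$
This is multiplicative in $q$. For $(q,2\Delta_1)=1$, evaluating the Gauss sums gives
$$S_q(c)=\chi(q)q^2\,\mathfrak r_q(Q_1^*(c)),\tag{17}$$
where $\mathfrak r_q$ is the Ramanujan sum.

**Lemma 8.** *Let $\Lambda_q=AL+qL^*$.*

(a) *For all $c$, we have $|S_q(c)|\le4q^3\iota(\Lambda_q)^{1/2}1_{\Lambda_q}(c)$.*

(b) *For each $q$ there is a family of $\lessapprox1$ admissible lattices $\Lambda$ such that, whenever $Q_1^*(c)=0$,*
$$S_q(c)\ll q^3D^{-1/2}\sum_\Lambda\iota(\Lambda)^{1/2}1_\Lambda(c).$$

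*Proof.* (a) Translating $x$ by $y\in q\Lambda_q^*$ multiplies the inner sum by $e(c\cdot y/q)$. So the inner sum vanishes unless $c\in\Lambda_q$. Its squared modulus is at most
$$q^4\#\{y\in L/qL:2Ay\in qL^*\}\le(2,q)^4q^4\iota(\Lambda_q).$$

(b) We work prime by prime and intersect the resulting lattices. At $p=2$ and at $p\nmid D$ we use the bound just proved. For odd $p\mid D$ and $q=p^k$ with $k\ge0$, we must gain $p^{-1/2}$, and we do so with at most three lattices.

Diagonalise as in §4.1. Then $c\in\Lambda_q$ means that $p^{\min(e_i,k)}\mid c_i$ for all $i$. For such $c$, evaluating the Gauss sums gives
$$|S_q(c)|=q^2\iota(\Lambda_q)^{1/2}\Big|\sum_{(a,q)=1}\Big(\frac ap\Big)^\nu e\Big(\frac{an}q\Big)\Big|,\tag{18}$$
where
$$\nu=\sum_{e_i\le k}(k-e_i),\qquad n=\sum_{e_i\le k}\frac{c_i^2}{u_ip^{e_i}}.$$
The sum over $a$ has modulus at most $qp^{-1/2}$, unless $\nu$ is even and $q\mid n$.

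Consider that remaining case. Since $p\mid D$, the sum $\sum e_i$ is odd, and so $e_4>k$. Write $c_i=p^kb_i$ when $e_i>k$. The conditions $Q_1^*(c)=0$ and $q\mid n$ give
$$\sum_{e_i>k}\frac{b_i^2}{u_ip^{e_i-k}}\in\mathbb Z_p,\qquad\text{so}\qquad\sum_{e_i=e_4}\frac{b_i^2}{u_i}\equiv0\pmod p.$$
By $(*)$, this congruence involves at most two variables. So $c$ lies in one of at most two sublattices $\Lambda\subset\Lambda_q$ of index $p$, each defined by a linear congruence in those variables. These sublattices contain $AL$, on which those variables vanish modulo $p$. They satisfy $\iota(\Lambda_q)^{1/2}=p^{-1/2}\iota(\Lambda)^{1/2}$, as required. ∎

**Lemma 9.** *Let $h$ be supported in $[1/2,2]$, with $\|h\|_{C^2}\ll1$. For $t\in\mathbb R$ and $0<R\ll B^{O(1)}$,*
$$\sum_{(n,2\Delta_1)=1}\chi(n)\frac{\varphi(n)}n\,h\Big(\frac Rn\Big)e\Big(\frac{tR}n\Big)\lessapprox\sqrt{D(1+|t|)}.$$

*Proof.* We have
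$$1_{(n,2\Delta_1)=1}\frac{\varphi(n)}n=\sum_{m\mid n}\mu(m)\frac{(m,2\Delta_1)}m,\qquad\sum_{m\le2R}\frac{(m,2\Delta_1)}m\lessapprox1.$$
So it suffices to treat the sum without $\varphi(n)/n$ and the coprimality condition, uniformly in $R$. By Poisson summation, its modulus is at most
$$\frac R{\sqrt D}\sum_{k\ne0}\Big|\int h(1/y)\,e\Big(\frac ty-\frac{kRy}D\Big)dy\Big|.$$
Put $k_0=8D(1+|t|)/R$. For $|k|\le k_0$ the integral is $O((1+|t|)^{-1/2})$, by the second derivative test. For $|k|>k_0$ it is $O((D/(kR))^2)$, by two integrations by parts. Summing over $k$ gives the result. ∎

## 5. Proof of Proposition 6

### 5.1. The delta symbol

Fix a smooth function $\psi_0$ equal to $1$ on $[-4,4]$ and supported in $[-5,5]$. Write $x/B=\ell z$, and put
$$F(z)=f^\pm(\ell z)\prod_i\psi_0(z_i).$$
The sum in Proposition 6 equals $\mathcal N=\sum_{z\in L,\,Q_1(z)=0}F(z)$.

Let $\omega_0$ be the even function equal to $1_{[2,3]}*\psi$ on $[0,\infty)$, and put $\omega(t)=T^{-1}\omega_0(t/T)$. Since $T$ is an integer, Poisson summation gives $\sum_{d\ge1}\omega(d)=1$. As in [8],
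$$1_{n=0}=\sum_{d\mid n}\big(\omega(d)-\omega(n/d)\big)=\sum_{q\ge1}\mathfrak r_q(n)W_q(n),$$
where
$$W_q(n)=\sum_{r\ge1}\frac{\omega(qr)-\omega(n/(qr))}{qr}.$$
Poisson summation over $L$ now gives
$$\mathcal N=V\sum_{q\ge1}\sum_{c\in L^*}q^{-4}S_q(c)I_q(c),\qquad I_q(c)=\int F(z)W_q(Q_1(z))e(-c\cdot z/q)\,dz.\tag{19}$$
Only $q\ll T$ contribute, because $Q_1\ll T^2$ on the support of $F$.

We use the standard estimate
$$\int\psi_1(z)e(az^2+bz)\,dz\ll_m(1+|a|)^{-1/2}\Big(1+\frac{|b|}{1+|a|}\Big)^{-m},\tag{20}$$
valid for every $m$, uniformly for $\psi_1$ in a bounded family of test functions. We also have
$$\widehat f_0(y)=\frac{\sin(2\pi\kappa y)}{\pi y}\widehat\psi(\eta y),\qquad\|\widehat f_0\|_1\lessapprox1.\tag{21}$$

### 5.2. The term $c=0$

We use a Mellin transform, in the spirit of Getz [9]. Let $J(\alpha)=\int F(z)e(\alpha Q_1(z))\,dz$, and define $X$ by
$$X^2=T^4\prod|\delta_i|^{1/2}=V|\Delta_1|^{1/2}\le T^4.$$
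Fourier inversion of $f_0$, together with (20) and (21), gives $J(\alpha)\lessapprox\min(1,|\alpha X|^{-2})$.

The contribution of $c=0$ to (19) is $V\sum_{q,r}q^{-4}S_q(0)\,\mathcal G(qr)$, where
$$\mathcal G(d)=\frac1d\int F(z)\big(\omega(d)-\omega(Q_1(z)/d)\big)dz=J(0)\frac{\omega(d)}d-\int\widehat\omega(d\alpha)J(\alpha)\,d\alpha.$$
The function $\mathcal G$ vanishes for large $d$, and it and all its derivatives in $\log d$ are bounded. So its Mellin transform $\widetilde{\mathcal G}$ is holomorphic for $\Re s>0$ and decays rapidly on vertical lines. The contribution is therefore
$$\frac V{2\pi i}\int_{(2)}\zeta(s)Z(s)\widetilde{\mathcal G}(s)\,ds,\qquad Z(s)=\sum_qq^{-4-s}S_q(0).$$

The first expression for $\mathcal G$ shows that $\widetilde{\mathcal G}(1)=0$. The second gives, for $0<\Re s<1$,
$$\widetilde{\mathcal G}(s)=J(0)T^{s-2}\int_0^\infty\omega_0(t)t^{s-2}dt-T^{-s}\int_0^\infty\widehat\omega_0(t)t^{s-1}dt\int_{\mathbb R}J(\alpha)|\alpha|^{-s}d\alpha.$$
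This continues to $\Re s>-1$, still with rapid decay. Since $\widehat\omega_0(0)=2$, its only pole is at $s=0$, with residue $-2\int J$.

By (17),
$$Z(s)=\sum_{q\mid(2\Delta_1)^\infty}q^{-4-s}S_q(0)\prod_{p\nmid2\Delta_1}\frac{1-\chi(p)p^{-s-2}}{1-\chi(p)p^{-s-1}}.$$
Lemma 8(b) gives $S_q(0)\lessapprox q^3(|\Delta_1|/D)^{1/2}$. So $Z$ is holomorphic for $\Re s>-1$, and $Z(0)=\mathfrak S_1$. On $\Re s=-1+\varepsilon$, the convexity bound for $L(s+1,\chi)$ gives $Z(s)\lessapprox|\Delta_1|^{1/2}(1+|s|)$.

Move the contour to this line. The new integral is
$$\lessapprox X^2\big(T^{-3+\varepsilon}+T^{1-\varepsilon}X^{-2+\varepsilon}\big)\ll T^{1+\varepsilon}.$$
Since $\zeta(0)=-1/2$, the residue at $0$ is $V\mathfrak S_1\int J$. The cutoff $\prod\psi_0(z_i)$ equals $1$ on all real zeros in the support of $f^\pm(\ell z)$. Changing variables therefore gives $V\int J=gB^2\sigma_\infty(f^\pm)$. Thus $c=0$ contributes
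$$\sigma_\infty(f^\pm)\mathfrak SB^2+O_\varepsilon(B^\varepsilon T).\tag{22}$$

### 5.3. The integrals for $c\ne0$

Put $\omega_*=\int_0^\infty\omega_0(t)\,dt/t$ and
$$h_1(s)=\sum_{r\ge1}\frac{\omega_0(rs)}r-\omega_*,\qquad h_2(s)=\sum_{r\ge1}\frac{\omega_0(s/r)}r-\omega_*.$$
Then
$$W_q(n)=(qT)^{-1}\big(h_1(q/T)-h_2(n/(qT))\big).$$
Apply Poisson summation in $r$; in both sums the zero frequency is $\omega_*$. It follows that $h_2$ is a Schwartz function, and that $(s\frac d{ds})^jh_1(s)\ll_js$ for $0<s\ll1$.

Insert a smooth dyadic partition of unity in $q$. A typical piece has weight $\Omega(u)$, where $u=q_0/q$, the function $\Omega$ is supported in $[1/2,2]$, and $1\ll q_0\ll T$. Substituting $z\mapsto z/u$ in (19) gives
$$I_q(c)=\frac{u^{-3}}{q_0T}\Big(h_1\Big(\frac{q_0}{uT}\Big)K_u(0,c)-u\int\widehat h_2(u\beta)K_u(\beta,c)\,d\beta\Big),$$
where
$$K_u(\beta,c)=\int F(z/u)\,e\Big(\frac{\beta Q_1(z)}{q_0T}-\frac{c\cdot z}{q_0}\Big)dz.$$
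The phase no longer depends on $u$. Fourier inversion of $f_0$ gives
$$K_u(\beta,c)=\int_{\mathbb R^4}\prod_ju\widehat f_0(uy_j)\prod_i\Big(\int\psi_0(z_i/u)e(a_iz_i^2+b_iz_i)\,dz_i\Big)dy,$$
with $a_i=\beta T\delta_i/q_0$ and $b=\ell^Ty-c/q_0$.

The inner integrals and their $u$-derivatives satisfy (20). By (21), $u\widehat f_0(uy_j)$ is a sum of at most two terms $e(tu)h(u)$, where $t\ll|y_j|$ and
$$\|h\|_{C^2[1/2,2]}\ll_m(1+|y_j|)^{-1}(1+\eta|y_j|)^{-m}.$$

Let $P=B^\varepsilon$. By rapid decay and (15), we may restrict to
$$|\beta|\le P,\qquad|y|\le P/\eta,\qquad|b_i|\le P(1+|a_i|),$$
at a total cost $O_\varepsilon(1)$ in (19). These restrictions do not involve $u$, and they force $|c|\ll B^{O(1)}$. As $\varepsilon$ is arbitrary, we absorb bounded powers of $P$ into $\lessapprox$.

Put
$$\lambda=1+\frac{|\beta|T}{q_0},\qquad\rho=\frac{q_0\lambda}T=\frac{q_0}T+|\beta|,\qquad w_i=\frac{1+|a_i|}\lambda,\qquad w=\prod w_i.$$
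Then $|\delta_i|\le w_i\le1$ and $\rho\lessapprox1$. Let $\mathcal W$ be the box $|c_i|\le P\rho Tw_i$, and define
$$E_\beta(c)=\lambda^{-2}w^{-1/2}\int_{|y|\le P/\eta}\frac{1_{\mathcal W}(c-q_0\ell^Ty)}{\prod_j(1+|y_j|)}\,dy,\qquad E(c)=\frac{q_0}TE_0(c)+\int_{|\beta|\le P}E_\beta(c)\,d\beta.$$
We have shown the following.

$(**)$ *After truncation, $\Omega(u)I_{q_0/u}(c)$ is an integral of functions $e(tu)h(u)$ against a complex measure of total variation $\ll E(c)/(q_0T)$. Here $|t|\lessapprox1/\eta$, and $h$ is supported in $[1/2,2]$ with $\|h\|_{C^2}\le1$.*

**Lemma 10.** *For every admissible $\Lambda$,*
$$\iota(\Lambda)^{1/2}\sum_{0\ne c\in\Lambda}E(c)\lessapprox\frac{\Theta q_0^2T^2}V.$$

*Proof.* The weight $\prod(1+|y_j|)^{-1}$ on $|y|\le P/\eta$ is majorised by a sum of $\lessapprox1$ uniform probability densities on boxes centred at $0$. Under $y\mapsto q_0\ell^Ty$, each becomes the uniform density on a symmetric convex body $\mathcal Y$. We have
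$$\frac{\operatorname{vol}(\mathcal Y\cap(c+\mathcal W))}{\operatorname{vol}\mathcal Y}\ll\frac{\operatorname{vol}\mathcal W}{\operatorname{vol}(\mathcal Y+\mathcal W)}1_{\mathcal Y+\mathcal W}(c).$$
To see this, note that by John's theorem, after a linear change of variables, both bodies are comparable to axis-parallel boxes.

Apply Lemma 7 with $K=\mathcal Y+\mathcal W$. This gives
$$\iota(\Lambda)^{1/2}\sum_{0\ne c\in\Lambda}E_\beta(c)\lessapprox\lambda^{-2}w^{-1/2}\cdot\rho^4T^4w\cdot\frac{\rho^{-3}\Theta}{Vw^{1/2}}=\frac{\Theta q_0^2T^2}{V\rho}.$$
Finally, $\rho=q_0/T$ when $\beta=0$, and $\int_{|\beta|\le P}d\beta/\rho\lessapprox1$. ∎

### 5.4. Summing over $q$

Write $q=q_1q_2$ with $q_1\mid(2\Delta_1)^\infty$ and $(q_2,2\Delta_1)=1$. There are $\lessapprox1$ choices of $(q_0,q_1)$. Fix one, and put $R=q_0/q_1$.

*Terms with $Q_1^*(c)\ne0$.* For $n\ne0$ we have
$$\sum_{q_2\le2R}|\mathfrak r_{q_2}(n)|\le\sum_{q_2\le2R}(q_2,n)\ll R\,\tau(|n|).$$
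By (17) and $(**)$, these terms contribute
$$\lessapprox\frac V{q_0^2T}\sum_{c\ne0}\frac{|S_{q_1}(c)|}{q_1^3}E(c)\lessapprox\Theta T$$
to (19). The last step uses Lemmas 8(a) and 10.

*Terms with $Q_1^*(c)=0$ and $c\ne0$.* Now
$$q^{-4}S_q(c)=\frac{S_{q_1}(c)}{q_1^3}\cdot\frac u{q_0}\cdot\chi(q_2)\frac{\varphi(q_2)}{q_2},\qquad u=\frac R{q_2}.$$
By $(**)$ and Lemma 9, these terms contribute
$$\lessapprox\Big(\frac D\eta\Big)^{1/2}\frac V{q_0^2T}\sum_{\substack{c\ne0\\Q_1^*(c)=0}}\frac{|S_{q_1}(c)|}{q_1^3}E(c)\lessapprox\eta^{-1/2}\Theta T.$$
The last step uses Lemmas 8(b) and 10.

Together with (14) and (22), this proves Proposition 6. ∎

## 6. Proofs of the theorems

Let $N^*(B)$ count all integer zeros of $Q$ with $|x|\le B$. Summing Proposition 3 over common divisors gives
$$N^*(B)\lessapprox B^{4/3}+B^2/H\tag{23}$$
for all $Q$. Also
$$1_{|x|\le1-2\eta}\le f^-\le1_{|x|\le1}\le f^+\le1_{|x|\le1+2\eta}.$$
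By positivity and homogeneity of the Leray measure, $\sigma_\infty(f^+)\ge\sigma_\infty$ and $\sigma_\infty(f^\pm)=(1+O(\eta))\sigma_\infty$.

Apply Proposition 6 to $f^+$ with $B=H^{3/2}$ and $\eta=1/4$, and compare with (23). This gives $\sigma_\infty\mathfrak SH^3\ll_\varepsilon H^{2+\varepsilon}$, that is,
$$c_Q\ll_\varepsilon H^{-1+\varepsilon}.\tag{24}$$

*Proof of Theorem 1.* We claim that
$$N^*(B)=\sigma_\infty\mathfrak SB^2+O_\varepsilon(B^{4/3+\varepsilon}).$$
If $H\ge B^{2/3}$, then both $N^*(B)$ and the main term are $O_\varepsilon(B^{4/3+\varepsilon})$, by (23) and (24).

If $H<B^{2/3}$, take $\eta=H/(4B^{2/3})$ and apply Proposition 6 to $f^+$ and $f^-$. With (24), this gives
$$|N^*(B)-\sigma_\infty\mathfrak SB^2|\lessapprox\frac{\eta B^2}H+B\Big(\frac H\eta\Big)^{1/2}\ll B^{4/3}.$$
This proves the claim.

Finally, $N(B)=\sum_{d\le B}\mu(d)\big(N^*(B/d)-1\big)$. The error terms sum to $O_\varepsilon(B^{4/3+\varepsilon})$. Completing the sum $\sum\mu(d)d^{-2}$ costs $O(B)$, since $c_Q\ll1$ by (24). ∎

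*Proof of Theorem 2.* In view of (6), (24) and Theorem 1, only the second bound for $c_Q$ remains. Majorising the unit box by a Gaussian gives
$$\sigma_\infty\ll\int|\alpha d_1|^{-1/2}\min\big(1,|\alpha^3d_2d_3d_4|^{-1/2}\big)\,d\alpha\ll|d_1|^{-1/2}|d_2d_3d_4|^{-1/6}\asymp\|M\|^{-1/3}|\Delta|^{-1/6}.$$

Formulae (17) and (18) and Lemma 8(a) apply equally to $(\mathbb Z^4,Q)$, and $\sigma_p=\sum_{k\ge0}p^{-4k}S_{p^k}(0)$. There are three cases.

- If $p\nmid2\Delta$, then $\sigma_p=(1-\chi(p)p^{-2})/(1-\chi(p)p^{-1})$.
- If $p$ is odd and $p\,\|\,\Delta$, then (18) vanishes at $c=0$ for all $k\ge1$. So $\sigma_p=1$.
- If $p\mid2\Delta_{\rm bad}$, put $m=v_p(\Delta)$. The entries of $M$ are coprime, so $\iota(\Lambda_{p^k})\le p^{\min(3k,m)}$. Hence $\sigma_p=O\big(\sum_k\min(p^{k/2},p^{m/2-k})\big)=O(p^{m/6})$, with an absolute constant.

Therefore $\mathfrak S\ll_\varepsilon\Delta_{\rm bad}^{1/6+\varepsilon}L(1,\chi)$, which completes the proof. ∎
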